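\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\les}{\lesssim}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\nm}[1]{\|#1\|_*}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ {\bf #1}}

\begin{document}

\title[Hyperbolic Anderson model and KPZ fluctuation]
{Hyperbolic Anderson model with L\'evy white noise:\\
KPZ fluctuation and increasing subsequences}
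\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time behavior of the one-dimensional hyperbolic Anderson model driven by a pure-jump L\'evy white noise with positive mean. When the mean is large compared with the variance, we couple the solution with the stochastic heat equation so that their ratio stays close to one for a time that exceeds the natural Kardar--Parisi--Zhang (KPZ) time by a power. It follows that the logarithm of the solution converges to the KPZ equation, and that it has Tracy--Widom fluctuations on longer time scales. The jumps may have both signs, so the solution need not be positive. For Poisson noise, the solution is the generating function of the increasing subsequences of a random permutation. We deduce that the number of increasing subsequences of length $k$ in a uniform permutation of size $n$ obeys the law of large numbers if and only if $k=o(n^{2/5})$. This determines the critical exponent that Pinsky (Ann. Probab., 2007) had located in $[\frac25,\frac49]$. We also identify the limit law for $k\asymp n^{2/5}$, and prove Tracy--Widom fluctuations for $n^{2/5}\ll k\ll n^{12/29}$. The proofs combine the Markov property along light rays with a stability estimate for signed perturbations of products of positive random operators.
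\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stochastic wave equation with a non-centered L\'evy white noise}

A stochastic partial differential equation on the line can fluctuate in two directions. At a fixed time, averaging over a long interval usually produces a Gaussian limit. At a fixed point and large time, multiplicative noise produces intermittency. For the heat equation the second direction is understood in detail: the logarithm of the solution solves the KPZ equation and has Tracy--Widom fluctuations of order $t^{1/3}$ \cite{ACQ}. For the wave equation, the long-time results known to us concern rates of exponential growth \cite{DM,BN}. This article is about the fluctuations around that growth.

Let $\nu$ be a measure on $\R\setminus\{0\}$, put $m_p=\int|z|^p\nu(dz)$, and assume
\[
0<m_2<\infty,\qquad m_4<\infty .
\]
Let $\widehat N$ be a compensated Poisson random measure with intensity $dt\,dx\,\nu(dz)$, and let $L(A)=\int_{A\times\R}z\,\widehat N(dt,dx,dz)$. For a constant $m>0$ we consider the \emph{hyperbolic Anderson model}
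\begin{equation}\label{wave}
\partial_t^2u=\partial_x^2u+u\,(m+\dot L),\qquad t>0,\ x\in\R,
\end{equation}
with one of two initial conditions:
\[
\text{(flat)}\quad u(0,\cdot)=1,\ \partial_tu(0,\cdot)=0;\qquad\qquad
\text{(delta)}\quad u(0,\cdot)=0,\ \partial_tu(0,\cdot)=\delta_0 .
\]
Both were studied by Balan and Zheng \cite{BZ} for the centered noise, $m=0$.

\step{Mild solution.} Put $G(t,x)=\frac12\ind_{\{|x|<t\}}$. A solution is a predictable field with locally bounded second moments such that
\[
u(t,x)=u_0(t,x)+\int_0^t\!\!\int_\R G(t-t',x-x')\,u(t',x')\,\big(m\,dt'dx'+L(dt',dx')\big).
\]
Here $u_0=1$ in the flat case and $u_0=G$ in the delta case. Picard iteration gives a unique solution, as in \cite{BN} and \cite[Proposition 3.1]{BZ}. In the flat case $\E u(t,x)=\cosh(\sqrt m\,t)$. We ask:
\begin{equation}\label{quest}
\textit{Does $\log|u(t,x)|$ have KPZ fluctuations when $t$ is large?}
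\end{equation}

\step{Scales.} We answer \eqref{quest} when the first two of the following numbers are small:
\begin{equation}\label{scales}
\eps=\frac{m_2}{4m},\qquad \vt=\eps\sqrt{\frac{m_4}{m_2}},\qquad
t_*=\frac{16m^{3/2}}{m_2^2},\qquad x_*=\frac{4\sqrt m}{m_2}.
\end{equation}
This happens if the mean is large, or if the noise is positive with small jumps. We use coordinates $(s,y)$ in which the lines of constant $s$ are light rays:
\begin{equation}\label{coord}
t=t_*(s+\eps y),\qquad x=x_*y .
\end{equation}
The normalized solution is
\begin{equation}\label{defv}
v(s,y)=2e^{-\sqrt m\,t}u(t,x)\ \ \text{(flat)},\qquad
v(s,y)=2\eps^{-1}e^{-\sqrt m\,t}u(t,x)\ \ \text{(delta)}.
\end{equation}
We compare it with the solution of the stochastic heat equation
\begin{equation}\label{SHE}
\partial_sZ=\tfrac12\partial_y^2Z+Z\dot W,\qquad Z(0,\cdot)=1\ \text{(flat)},\quad Z(0,\cdot)=\delta_0\ \text{(delta)},
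\end{equation}
where $W$ is a Gaussian space-time white noise. The field $\log Z$ is the Cole--Hopf solution of the KPZ equation.

\subsection{Main results}

Let $\chi_1$ and $\chi_2$ have the GOE and GUE Tracy--Widom laws.

\begin{theorem}\label{thm:main}
For either initial condition, the following statements hold.

\smallskip\noindent{\rm(i)} Fix $\ell\in(0,1]$. There are $\eps_0,C>0$, depending only on $\ell$, such that for $\eps\le\eps_0$ the noises $L$ and $W$ can be coupled with the following property. If $M\ge\log(1/\eps)$ and
\begin{equation}\label{Delta}
\Delta:=M\big(\eps^{1/2}+\vt^{1/4}\big)+M^{5/2}\eps\le1,
\end{equation}
then, for $2\ell\le s\le M$ and $y^2\le sM$,
\begin{equation}\label{main}
\E\log\Big(1+\Big|\frac{v(s,y)}{Z(s,y)}-1\Big|\Big)\le C\Delta .
\end{equation}

\noindent{\rm(ii)} Fix $\nu$ and let $m\to\infty$. Then $v$ converges to $Z$ in finite-dimensional distributions on $(0,\infty)\times\R$.

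\smallskip\noindent{\rm(iii)} Fix $\nu$ and let $m,t\to\infty$ with $m^{3/2}\ll t\ll m^{7/4}$. Put $T=t/t_*$. Then $\PP(u(t,0)>0)\to1$, and
\[
T^{-1/3}\Big(\log\frac{|u(t,0)|}{\E u(t,0)}+\frac T{24}\Big)\ \xrightarrow{\rm law}\
\begin{cases}\frac12\,\chi_1&\text{(flat)},\\[2pt] 2^{-1/3}\chi_2&\text{(delta)}.\end{cases}
\]
\end{theorem}

The second theorem applies (i) to a Poisson noise. Let $X_{n,k}$ be the number of increasing subsequences of length $k$ in a uniform permutation of $\{1,\dots,n\}$, so that $\E X_{n,k}=\binom nk/k!$. Put $\zeta_T=Z(T,0)/\E Z(T,0)$, with the delta initial condition. The variable $\zeta_T$ is non-degenerate, and its law is computed in \cite{ACQ}.

\begin{theorem}\label{thm:perm}
Let $n\to\infty$, $k=k_n\le n$ and $T_n=k^5/(2n^2)$.

\smallskip\noindent{\rm(i)} If $T_n\to T\in(0,\infty)$, then $X_{n,k}/\E X_{n,k}\to\zeta_T$ in law.

\smallskip\noindent{\rm(ii)} If $n^{2/5}\ll k\ll n^{12/29}$, then
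\[
\Big(\frac{4n^2}{k^5}\Big)^{1/3}\Big(\log\frac{X_{n,k}}{\E X_{n,k}}+\frac{k^5}{48n^2}\Big)\ \xrightarrow{\rm law}\ \chi_2 .
\]

\noindent{\rm(iii)} If $k\gg n^{2/5}$, then $X_{n,k}/\E X_{n,k}\to0$ in probability.
\end{theorem}

Pinsky proved that $X_{n,k}/\E X_{n,k}\to1$ in probability when $k=o(n^{2/5})$ \cite{P06}, and that this fails when $\limsup k/n^{4/9}=\infty$ \cite{P07}. He left open whether a critical exponent exists, and where it lies in $[\frac25,\frac49]$. Theorem \ref{thm:perm} shows that \emph{the law of large numbers holds if and only if $k=o(n^{2/5})$}. It also shows that the Tracy--Widom law, known for the longest increasing subsequence \cite{BDJ}, already governs the number of much shorter ones.

Limit theorems for L\'evy-driven equations in the random field setting were initiated in \cite{BZ}, with spatial ergodicity and a central limit theorem for spatial averages. Later work treats an almost sure version \cite{BXZ}, nonlinear coefficients \cite{BZ2}, colored noise \cite{BS} and the heat equation \cite{BLW,LW}. Time is fixed in all these papers, and the limits are Gaussian. To our knowledge, Theorem \ref{thm:main} (iii) is the first Tracy--Widom limit for a hyperbolic Anderson model.

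Part (ii) of Theorem \ref{thm:main} is the expected combination of two known mechanisms. One is the Smoluchowski--Kramers approximation of a damped wave equation by a heat equation \cite{CF}. The other is the intermediate disorder limit of directed polymers, obtained by chaos expansions in \cite{AKQ,CSZ}, and in \cite{Co} for a Poisson environment. We use that technique on time intervals of length one. On longer intervals it loses a factor $e^{Cs}$, because the second moment of $Z$ grows exponentially while $Z$ itself decays. It therefore stops at times $s$ of order $\log(1/\eps)$.

For lattice polymers, Tracy--Widom limits beyond the intermediate disorder window were obtained in \cite{KQ,Ra}, by matching moments with the log-gamma polymer. That method needs positive weights and a solvable model on the same space of paths, and we have neither for \eqref{wave}. Our main tool is Proposition \ref{prop:stab}. It shows that errors made in successive time intervals add up, instead of being amplified, if they are measured against the heat equation run backward from the observation point. The errors may be signed or complex. The complex case lets us isolate a single length $k$ in Theorem \ref{thm:perm}.

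We end with two remarks.

\begin{remark}
The noise is weak relative to its mean in all our results. We do not prove a Tracy--Widom limit for fixed $(m,\nu)$ as $t\to\infty$, and we say nothing about the centered case $m=0$. We do not expect the exponents $\frac74$ and $\frac{12}{29}$ to be optimal.
\end{remark}

\begin{remark}
(a) The coupling does not depend on $(s,y)$. Hence \eqref{main} also transfers joint limit laws at finitely many points from the KPZ equation to \eqref{wave}.

(b) The ratio $X_{n,k}/\E X_{n,k}$ is the density of a permutation with a planted increasing subsequence of length $k$. Such a subsequence can therefore be detected with vanishing error probability exactly when $k\gg n^{2/5}$. In the setting of Theorem \ref{thm:perm} (i), the total variation distance to the uniform law tends to $\frac12\E|\zeta_T-1|$.
\end{remark}

\step{Organization of this paper.} Section \ref{S2} collects estimates for chaos series and facts about the heat equation, and constructs the coupling. Section \ref{S3} compares the two equations over one time interval. The theorems are proved in Section \ref{S4}.

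\section{Preliminaries}\label{S2}

\subsection{Notations and chaos series}

We fix $\ell\in(0,1]$. The constants $c,C$ and those implicit in $\les$ may depend on $\ell$, and $\eps$ is assumed small. We write $\|\cdot\|_2$ for the norm of $L^2(\Omega)$ and $p_s$ for the centered Gaussian density of variance $s$.

A \emph{kernel} is a complex function $A(s,y)$ on $\R^2$ that vanishes for $s\le0$. Let $\xi$ be a centered Gaussian or L\'evy white noise on $\R^2$ with unit variance. For a function $f$ on $\R^2$ we set
\[
\Xi(f,A,\xi)(P)=f(P)+\sum_{n\ge1}\int f(Q_1)A(Q_2-Q_1)\cdots A(P-Q_n)\,\xi(dQ_1)\cdots\xi(dQ_n).
\]
The integrands are ordered in time, so orthogonality of multiple integrals gives
\begin{equation}\label{iso}
\|\Xi(f,A,\xi)(P)\|_2^2=|f(P)|^2+\int|f(Q)|^2R_A(P-Q)\,dQ,\qquad R_A:=\sum_{n\ge1}(|A|^2)^{*n}.
\end{equation}
If $f$ is random and each $f(s,\cdot)$ is determined by the noise before time $s$, the same holds with $\E|f|^2$ in place of $|f|^2$, provided $f$ is independent of the noise on its time support. We measure kernels by
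\[
[A](s)=\int_\R|A(s,y)|^2dy+s^{1/2}\sup_y|A(s,y)|^2 .
\]

\begin{lemma}\label{lem:conv}
{\rm(i)} If $[A](s)\les s^{-1/2}$ on $(0,s_0]$, then on the same interval
\[
\int_\R R_A(s,y)\,dy\les s^{-1/2}e^{Cs},\qquad R_A(s,y)\le|A(s,y)|^2+Cs^{-1/2}e^{Cs}.
\]

\noindent{\rm(ii)} Let $A_0,\dots,A_n$ satisfy $[A_i](s)\les s^{-1/2}$ on $(0,2]$. Suppose that one of them satisfies $[A_i](s)\les s^{-1/2}\big(\min(1,h^2/s)+\kappa^2\big)$, where $h,\kappa\le1$. Then for $l\in[\ell,2]$ and all $y$,
\[
(|A_0|^2*\cdots*|A_n|^2)(l,y)\le C^{n+1}(h+\kappa^2)/\sqrt{n!}\,.
\]
\end{lemma}

\begin{proof}
If $s_0+\dots+s_n=s$, the largest duration is at least $s/(n+1)$. Bound the corresponding factor in $L^\infty(dy)$ and the others in $L^1(dy)$. This gives
\[
(|A_0|^2*\cdots*|A_n|^2)(s,y)\le\Big(\frac{n+1}s\Big)^{1/2}\big([A_0]*\cdots*[A_n]\big)(s).
\]
The $n$-fold convolution of $s^{-1/2}$ is $\pi^{n/2}s^{n/2-1}/\Gamma(n/2)$. Summing over $n$ proves the second bound in (i), and the first follows by using $L^1(dy)$ for all factors. For (ii), use in addition
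\[
\int_0^l s^{-1/2}\big(\min(1,h^2/s)+\kappa^2\big)(l-s)^{-1/2}ds\les h+\kappa^2 .\qedhere
\]
\end{proof}

\subsection{The stochastic heat equation}

Let $\cZ(s,y;s',y')$ be the solution of \eqref{SHE} at $(s',y')$, started from $\delta_y$ at time $s$. It equals $\Xi(p(\cdot-(s,y)),p,W)(s',y')$, and its mean is $p_{s'-s}(y'-y)$. We use three known facts.

\smallskip\noindent{\bf(Z1)} $\cZ$ has a continuous, strictly positive version that satisfies the Chapman--Kolmogorov equation \cite{AJRS}.

\smallskip\noindent{\bf(Z2)} There is $K=K(\ell)\ge1$ such that $\|\cZ/\E\cZ\|_2\le K$ and $\|\E\cZ/\cZ\|_2\le K$, for all $y,y'$ and all $s'-s\in[\ell,2]$ \cite{MF,AJRS}.

\smallskip\noindent{\bf(Z3)} As $T\to\infty$, the variable $T^{-1/3}\big(\log(Z(T,0)/\E Z(T,0))+T/24\big)$ converges in law to $2^{-1/3}\chi_2$ in the delta case \cite{ACQ}, and to $\frac12\chi_1$ in the flat case \cite{QS,Vi,Wu}.

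\smallskip
Suppose that a time interval is the union of $n$ intervals with lengths in $[\ell,2]$. By (Z1), the ratio $\cZ/\E\cZ$ over the whole interval is an average of products of $n$ independent ratios. Jensen's inequality and (Z2) then give
\begin{equation}\label{neg}
\|\E\cZ/\cZ\|_2\le K^n .
\end{equation}
The same bound holds for $Z$ with the flat initial condition.

\subsection{Coupling of the noises}\label{SS:coupling}

Extend $L$ to the whole plane, and let $\xi$ be the image of $\frac\eps2L$ under the change of variables \eqref{coord}. Since $m_2t_*x_*=4/\eps^2$, the noise $\xi$ has unit variance. Its jumps are $\eps z/2$.

We use the following consequence of a theorem of Rio \cite{Rio}, due to Fournier \cite{Fo}. A centered infinitely divisible law with L\'evy measure $\nu'$ and no Gaussian part is within squared $2$-Wasserstein distance $C\int z^4\nu'(dz)/\int z^2\nu'(dz)$ of the Gaussian law with the same variance. The constant $C$ is universal.

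We may assume $\vt\le1$. Put $h^2=\ell/\lceil1/\vt\rceil$, and partition the plane into grid boxes $B$ of duration $h^2$ and width $h$. Independently for each box, couple $\xi(B)$ with a Gaussian variable $W(B)$ of variance $|B|=h^3$ so that
\begin{equation}\label{box}
\|\xi(B)-W(B)\|_2\les\vt\les\vt^{1/4}|B|^{1/2}.
\end{equation}
Complete these variables to a white noise $W$, using independent randomness in each box. The restrictions of $(\xi,W)$ to distinct boxes are independent. In particular, the past and the future of $(\xi,W)$ are independent at every multiple of $\ell$.

\section{The hyperbolic Anderson model along light rays}\label{S3}

\subsection{Chaos expansion and Markov property}

For Theorem \ref{thm:perm} we need to multiply the noise $m+\dot L$ by $\eta^2$, where $\eta\in\mathbb C$ and $|\eta|\le1$. We allow this in the delta case only, and then set
\[
v=2\eta^2\eps^{-1}e^{-\eta\sqrt m\,t}u .
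\]
In the flat case $\eta=1$. To a point or an increment $(s,y)$ we associate
\[
b=\frac s{2\eps^2}=\frac{\sqrt m}2(t-x),\qquad a=b+\frac y\eps=\frac{\sqrt m}2(t+x).
\]
Let $I_j$ be the modified Bessel functions. For $j=0,1$ define
\[
\gamma_j(a,b)=e^{-\eta(a+b)}(b/a)^{j/2}I_j(2\eta\sqrt{ab})\,\ind_{\{a,b>0\}},\qquad
g_j(s,y)=\eta^{2-j}\eps^{-1}\gamma_j(a,b).
\]

In the Picard series for $u$, sum the Lebesgue integrations that lie between consecutive stochastic ones. Since $\sum_{i\ge0}(\eta^2m)^iG^{*(i+1)}=\frac12I_0(2\eta\sqrt{ab})\ind_{\{a,b>0\}}$, we obtain
\begin{equation}\label{chaos}
v=\Xi(g_0,g_0,\xi)\ \ \text{(delta)},\qquad v=\Xi(f_0,g_0,\xi)\ \ \text{(flat)},
\end{equation}
where $f_0=(1+e^{-2(a+b)})\ind_{\{a+b>0\}}$.

Consider the complex measures
\[
S_s(dy)=e^{-\eta b}\delta_{-\eps b}(dy)+g_1(s,y)\,dy .
\]
Apart from the factor $e^{-\eta(a+b)}$, the measure $S_s$ is the convolution exponential of $\eta^2b\,\ind_{\{a>0\}}da$. Comparing power series gives $g_0(s+s',\cdot)=S_s*g_0(s',\cdot)$. For $\eta=1$, $S_s$ is a probability measure.

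A \emph{block} is a time interval that starts at a multiple of $\ell$ and has length $l\in[\ell,2\ell]$. For the block $(0,l]$, and a random function $\phi$ independent of the noises in that block, put
\[
\cK\phi(y')=\Xi(f,g_0,\xi)(l,y'),\qquad f(s,\cdot)=\ind_{\{s>0\}}S_s*\phi ,
\]
and $\cZ\phi(y')=\int\cZ(0,y;l,y')\phi(y)\,dy$. Other blocks are treated by translation.

Split each chain $Q_1,\dots,Q_n$ in \eqref{chaos} at the start of a block, and use $g_0(s+s')=S_s*g_0(s')$. In the delta case this shows that, on every block after time $0$, the operator $\cK$ maps the initial value of $v$ to its final value.

\subsection{Kernel estimates}

\begin{lemma}\label{lem:bessel}
Let $\re\eta\ge\frac12$, $|\eta|\le1$ and $j\in\{0,1\}$. Then
\begin{equation}\label{env}
|\gamma_j(a,b)|\les(1+b)^{-1/2}e^{-c(\sqrt a-\sqrt b)^2}.
\end{equation}
For $b\ge1$, $a\in\R$ and $z=(a-b)/\sqrt b$,
\begin{equation}\label{llt}
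\big|\gamma_j(a,b)-(4\pi b)^{-1/2}e^{-z^2/4}\big|\les b^{-1/2}\big(b^{-1/2}+|\eta-1|\big)e^{-c|z|}.
\end{equation}
\end{lemma}

\begin{proof}
In the sector $|\arg w|\le\pi/3$ we have $|I_j(w)|\les e^{\re w}\min(|w|^j,|w|^{-1/2})$. This gives \eqref{env} directly if $b\le1$ or $a\ge b/2$. In the remaining case, powers of $b$ are absorbed by the exponential.

In the same sector, $I_j(w)=e^w(2\pi w)^{-1/2}(1+O(1/|w|))$ for $|w|\ge c$. If $|a-b|\le b/2$, it follows that
\[
\gamma_j=(4\pi\eta b)^{-1/2}e^{-\eta(\sqrt a-\sqrt b)^2}\Big(1+O\Big(\frac{1+|z|}{\sqrt b}\Big)\Big).
\]
Here $(\sqrt a-\sqrt b)^2=z^2/4+O(|z|^3/\sqrt b)$ and $(\sqrt a-\sqrt b)^2\ge z^2/5$, which proves \eqref{llt}. If $|a-b|>b/2$, both terms in \eqref{llt} are $O(e^{-c|z|\sqrt b})$, and $|z|\sqrt b\ge b/2$.
\end{proof}

Since $(\sqrt a-\sqrt b)^2\ge c\min(y^2/s,|y|/\eps)$, the bound \eqref{env} gives
\begin{equation}\label{crude}
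\begin{gathered}
[g_0](s)\les s^{-1/2}\quad(s>0),\\
[e^{|y|}g_0](s)\les s^{-1/2},\qquad\int e^{|y|}|S_s|(dy)\les1\quad(s\le3).
\end{gathered}
\end{equation}

For the rest of this section, $\La$ is sufficiently large in terms of $\ell$, and
\begin{equation}\label{hyp}
\eps\La^3\le1,\qquad\vt^{1/2}\La\le1,\qquad|\eta|=1,\qquad|\eta-1|\le\eps\La .
\end{equation}
We need to compare the two equations between points at distance up to $\La$, where both propagators are very small. To do so we remove the slope, by a shear for the heat equation and by a Lorentz boost for the wave equation.

Let $|\la|\le\La/\ell$, $\mu=\eps\la$, $a'=(1-\mu)a$ and $b'=b/(1-\mu)$. Put
\[
p^\la(s,y)=p_s(y-\la s),\qquad g_j^\la(s,y)=\eta^{2-j}(1-\mu)^j\eps^{-1}\gamma_j(a',b').
\]
Because $a'b'=ab$ and $a+b-a'-b'=\la y-\la^2s/(2(1-\mu))$, we have
\begin{equation}\label{boost}
p_s(y)=e^{-(\la y-\la^2s/2)}p^\la(s,y),\qquad
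g_j(s,y)=e^{-\eta\left(\la y-\frac{\la^2s}{2(1-\mu)}\right)}g_j^\la(s,y).
\end{equation}
Factoring the same exponential out of $S_s$ leaves a measure $S_s^\la$ with density $g_1^\la$ and an atom of weight $e^{-\eta b'}$.

\begin{lemma}\label{lem:boost}
For $s\le2$ and $j=0,1$, we have $|S_s^\la|(\R)\les1$, $|g_j^\la|^2\les(s+\eps^2)^{-1}$, $[g_j^\la](s)\les s^{-1/2}$, and
\[
[g_j^\la-p^\la](s)\les s^{-1/2}\big(\min(1,\eps^2/s)+\eps^2\La^4\big).
\]
\end{lemma}

\begin{proof}
The first three bounds follow from \eqref{env}, and they imply the last one for $s\le4\eps^2$. For larger $s$, note that
\[
\eps(a'-b')=(1-\mu)(y-\la s)+O(\eps\La^2s),\qquad2\eps^2b'=s/(1-\mu).
\]
Thus \eqref{llt} gives $|g_j^\la-p^\la|\les s^{-1/2}(\eps s^{-1/2}+\eps\La^2)e^{-c|y-\la s|/\sqrt s}$.
\end{proof}

\subsection{Comparison over one block}

Fix the block $(0,l]$ and an end point $y'$. We split $\phi$ into its parts on $\{|y-y'|\le\La\}$ and $\{|y-y'|>\La\}$. For the first part, we also separate the density of $S_s$ from its atom. This gives
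\begin{equation}\label{dec}
\cK=\cZ+D+A+F,
\end{equation}
where $D$ is the integral operator with kernel
\[
D(y,y')=\big(\Xi(g_1(\cdot-(0,y)),g_0,\xi)(l,y')-\cZ(0,y;l,y')\big)\ind_{\{|y-y'|\le\La\}},
\]
and
\begin{align*}
A\phi(y')&=\Xi(f,g_0,\xi)(l,y'),\qquad f(s,y)=\ind_{\{s>0\}}e^{-\eta b}\big(\phi\ind_{\{|\cdot-y'|\le\La\}}\big)(y+\eps b),\\
F\phi(y')&=(\cK-\cZ)\big(\phi\ind_{\{|\cdot-y'|>\La\}}\big)(y').
\end{align*}

\begin{proposition}\label{prop:block}
Assume \eqref{hyp} and put $\rho=\eps^{1/2}+\vt^{1/4}+\eps\La^3$. For $\phi$ independent of the block, the following bounds hold.

\smallskip\noindent{\rm(i)} $\|D(y,y')\|_2\les\rho\,p_l(y'-y)$.

\smallskip\noindent{\rm(ii)} $\|A\phi(y')\|_2^2\les\eps^2\int p_l(y'-y)^2\|\phi(y)\|_2^2\,dy$.

\smallskip\noindent{\rm(iii)} $\|\cK\phi(y')\|_2+e^{\La^2/5}\|F\phi(y')\|_2\les\sup_ye^{-|y-y'|}\|\phi(y)\|_2$.

\smallskip\noindent{\rm(iv)} In the delta case, $\|v(l,y)-Z(l,y)\|_2\les\rho\,p_l(y)$ for $|y|\le\La$, and $\|v(l,y)\|_2+\|Z(l,y)\|_2\les e^{-\La^2/5}$ for $|y|>\La$.
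\end{proposition}

\begin{proof}
(i) Take $\la=(y'-y)/l$. Along any chain from $(0,y)$ to $(l,y')$, the exponentials in \eqref{boost} multiply to $e^{-\la^2l/2}$ for the heat equation. For the wave equation they multiply to $e^{-\la^2l/2}(1+O(\eps\La^3))$. Since $e^{-\la^2l/2}\les p_l(y'-y)$, it suffices to show that the two series built with the kernels $g_j^\la$ and $p^\la$ differ by $O(\rho)$ in $L^2(\Omega)$. Both series are bounded in $L^2(\Omega)$ by the proof of Lemma \ref{lem:conv}.

First replace each $g_j^\la$ by $p^\la$, one factor at a time, keeping the noise $\xi$. By Lemmas \ref{lem:boost} and \ref{lem:conv} (ii), this costs $O(\eps^{1/2}+\eps\La^2)$.

It remains to replace $\xi$ by $W$. The $n$-th integrand is now
\[
H_n=\prod_{i=0}^np^\la(Q_{i+1}-Q_i),\qquad Q_0=(0,y),\quad Q_{n+1}=(l,y').
\]
Define $\bar H_n$ by moving each of $Q_1,\dots,Q_n$ to the lower left corner of its box, and then replacing by zero every factor whose duration is less than $2h^2$. Since $|\la|h\les1$, the mean value theorem shows that a factor with original increment $(s,r)$ changes by at most
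\[
C\min(1,h/\sqrt s)\,s^{-1/2}e^{-c|r-\la s|/\sqrt s}\ind_{\{s>0\}}.
\]
Lemma \ref{lem:conv} (ii) gives $\|H_n-\bar H_n\|_{L^2}^2\le C^nh/\sqrt{n!}$. For either noise, passing to $\bar H_n$ therefore costs $O(h^{1/2})=O(\vt^{1/4})$.

The multiple integral of $\bar H_n$ against $\xi$ is $\sum\bar H_n(B_1,\dots,B_n)\xi(B_1)\cdots\xi(B_n)$, where the boxes lie in strictly increasing time rows. Replace $\xi$ by $W$ in one position at a time. At each replacement the summands of the difference are orthogonal. By \eqref{box}, the total change is $O(n\vt^{1/4}\|\bar H_n\|_{L^2})$. Summing over $n$ proves (i).

\smallskip
(ii) The term $f(l,y')$ vanishes, because $l/(2\eps)>\La$. By \eqref{iso},
\[
\|A\phi(y')\|_2^2=\int_{|y-y'|\le\La}\|\phi(y)\|_2^2\int_0^l|e^{-\eta b}|^2R_{g_0}(l-s,y'-y+\eps b)\,ds\,dy .
\]
For each $y$ we apply \eqref{boost} with $\la=(y'-y)/l$. By Lemmas \ref{lem:conv} (i) and \ref{lem:boost}, the inner integral is at most
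\[
Cp_l(y'-y)^2\int_0^le^{-cs/\eps^2}\Big(\frac1{l-s+\eps^2}+\frac1{\sqrt{l-s}}\Big)ds\les\eps^2p_l(y'-y)^2 .
\]

(iii) The bound on $\cK\phi$ follows from \eqref{iso}, \eqref{crude} and Lemma \ref{lem:conv} (i). For $F\phi$, consider the part of $\phi$ on $\{y'-y>\La\}$ and apply \eqref{boost} with $\la=\La/2$. On this set, the product of the exponentials along a chain, multiplied by $e^{|y-y'|}$, has modulus at most
\[
\exp\Big((y'-y)-\re\eta\Big(\frac{\La(y'-y)}2-\frac{\La^2}{4(1-\mu)}\Big)\Big)\le e^{-\La^2/5}.
\]
The remaining series is bounded in $L^2(\Omega)$, because $|S_s^\la|(\R)\les1$ and $[g_0^\la](s)\les s^{-1/2}$. The part on $\{y'-y<-\La\}$ is handled with $\la=-\La/2$. The same argument applies to $\cZ$.

\smallskip
(iv) The first bound is (i) with $g_0$ in place of $g_1$. For the second, use $\la=\pm\La/2$ as in (iii), and the pointwise bound in Lemma \ref{lem:conv} (i).
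\end{proof}

\section{Proof of main results}\label{S4}

\subsection{Stability of the heat flow}

Let $s\ge2\ell$ and $n=\lfloor s/\ell\rfloor$. Put $s_r=r\ell$ for $r<n$ and $s_n=s$. The $r$-th block is $(s_{r-1},s_r]$, and the noise before time $0$ is counted with the first block. For $2\le j\le r\le n$ let
\[
\cZ_{j,r}(y,y')=\cZ(s_{j-1},y;s_r,y').
\]
For $j=1$ we let $y$ range over a single point of unit mass, and put $\cZ_{1,r}(y,y')=Z(s_r,y')$. Write $p_{j,r}=\E\cZ_{j,r}$. Kernels act on functions by integration in $y$.

\begin{proposition}\label{prop:stab}
For $1\le j\le r\le n$, let $D_{j,r}$ be a complex random kernel that depends only on the noises in the blocks $j,\dots,r$. Suppose that $\|D_{j,r}(y,y')\|_2\le d_{j,r}\,p_{j,r}(y,y')$ for all $y,y'$. Define $V_0=1$ and
\begin{equation}\label{rec}
V_r=\cZ_{r,r}V_{r-1}+\sum_{j=1}^rD_{j,r}V_{j-1}.
\end{equation}
Then, for every $y_0$,
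\[
\E\log\Big(1+\Big|\frac{V_n(y_0)}{Z(s,y_0)}-1\Big|\Big)\le\sum_{j\le r}d_{j,r}K^{r-j+1}.
\]
\end{proposition}

\begin{proof}
Put $\psi_r=\cZ_{r+1,n}(\cdot,y_0)$ for $r<n$, and $\psi_n=\delta_{y_0}$. Let $N_r=\langle|V_r|,\psi_r\rangle$, so that $N_0=Z(s,y_0)$. By induction, $\E|V_r|$ is bounded by a multiple of $p_{1,r}$, so all the integrals below are finite. Set
\[
e_{j,r}=\frac{\langle|D_{j,r}|\,|V_{j-1}|,\psi_r\rangle}{\langle\cZ_{j,r}|V_{j-1}|,\psi_r\rangle},
\]
with $0/0=0$. By (Z1), the denominator equals $N_{j-1}$.

Condition on the noises outside the blocks $j,\dots,r$. This fixes the probability measure
\[
\pi(dy,dy')\ \propto\ |V_{j-1}(y)|\,p_{j,r}(y,y')\,dy\,\psi_r(dy'),
\]
and does not change the law of $(D_{j,r},\cZ_{j,r})$. By Jensen's inequality,
\[
e_{j,r}=\frac{\int|D_{j,r}|/p_{j,r}\,d\pi}{\int\cZ_{j,r}/p_{j,r}\,d\pi}
\le\int\frac{|D_{j,r}|}{p_{j,r}}\,d\pi\cdot\int\frac{p_{j,r}}{\cZ_{j,r}}\,d\pi .
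\]
The Cauchy--Schwarz and Minkowski inequalities, with \eqref{neg}, give $\E e_{j,r}\le d_{j,r}K^{r-j+1}$.

Put $e_r=\sum_{j\le r}e_{j,r}$. From \eqref{rec} and the positivity of $\cZ$,
\[
N_r\le N_{r-1}+\sum_{j\le r}e_{j,r}N_{j-1},\qquad
\big|\langle V_r,\psi_r\rangle-\langle V_{r-1},\psi_{r-1}\rangle\big|\le\sum_{j\le r}e_{j,r}N_{j-1}.
\]
The first inequality gives $N_r\le N_0\prod_{i\le r}(1+e_i)$ by induction. Summing the second one over $r$ then gives
\[
|V_n(y_0)-N_0|\le N_0\Big(\prod_{r\le n}(1+e_r)-1\Big).
\]
Hence the logarithm in the statement is at most $\sum_re_r$.
\end{proof}

\subsection{KPZ fluctuation}\label{SS:KPZ}

We prove slightly more than Theorem \ref{thm:main} (i). For any fixed $C_0$, the bound \eqref{main} holds in the delta case for all $\eta$ such that
\begin{equation}\label{eta}
|\eta|=1,\qquad|\eta-1|\le C_0\eps\sqrt M .
\end{equation}
The constants $\eps_0$ and $C$ then depend also on $C_0$.

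\begin{proof}[Proof of Theorem \ref{thm:main} {\rm(i)}]
Take $\La=C_1\sqrt M$, where $C_1\ge C_0$ is chosen in Step 2. Since $\Delta\le1$ and $M\ge\log(1/\eps)$, the conditions \eqref{hyp} hold for small $\eps$. Write $\cK_r=\cZ_{r,r}+D_r+A_r+F_r$ for the decomposition \eqref{dec} on the $r$-th block, and put
\[
\nm\phi=\sup_ye^{-|y|}\|\phi(y)\|_2 .
\]
By Proposition \ref{prop:block} (iii), $\nm{\cK_r\phi}\les\nm\phi$ and $\nm{F_r\phi}\les e^{-\La^2/5}\nm\phi$.

\step{Step 1: The initial condition.} In the delta case let $\hat v=v$. In the flat case let $\hat v=v+1-f_0$, where $v=0$ for $t\le0$. Put $U_r=\hat v(s_r,\cdot)$. We construct a function $V_1$, depending only on the first block, such that
\begin{gather}
\|V_1(y)-Z(\ell,y)\|_2\les(\rho+\eps^{1/2}\La)\,\E Z(\ell,y),\label{init1}\\
\nm{U_1-V_1}\les e^{-\La^2/5},\qquad\nm{U_r-\cK_rU_{r-1}}\les e^{-\La^2/5}\quad(r\ge2).\label{init2}
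\end{gather}
In the delta case, let $V_1=U_1$ on $[-\La,\La]$ and $V_1=Z(\ell,\cdot)$ elsewhere. The bounds follow from Proposition \ref{prop:block} (iv) and from $U_r=\cK_rU_{r-1}$.

In the flat case, let $V_1=U_1$ on $[-\La^2,\La^2]$ and $V_1=Z(\ell,\cdot)$ elsewhere. The part of the backward light cone of $(\ell,y)$ where $t>0$ has duration at most $2(\ell+\eps|y|)$ in the variable $s$. By \eqref{iso}, \eqref{crude} and Lemma \ref{lem:conv} (i), $\|U_1(y)\|_2\les e^{C\eps|y|}$. This proves the first bound in \eqref{init2}.

On the whole plane, $\hat v=1+\int g_0(\cdot-Q)(\hat v+f_0-1)(Q)\,\xi(dQ)$, and $S_s*1=1$. So $U_r-\cK_rU_{r-1}$ is the series $\Xi$ without its term of order zero, with first factor $f_0-1$ restricted to the $r$-th block. For $s\ge\ell$ we have $|f_0-1|\le2e^{|y|-\ell/(2\eps)}$. The second bound in \eqref{init2} now follows from \eqref{iso} and \eqref{crude}.

Similarly, $U_1-\cK_11$ is the series without its term of order zero, with first factor $f_0-\ind_{\{s>0\}}$. Moreover,
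\[
|f_0-\ind_{\{s>0\}}|(s,y')\le2\,\ind_{\{|s|\le2\eps|y'|\}}+e^{-s/\eps^2}\ind_{\{s>0\}}.
\]
Let $|y|\le\La^2$. Then only durations up to $3$ occur in the series at $(\ell,y)$, and the first indicator is at most $\ind_{\{|s|\le4\eps\La^2\}}+\ind_{\{|y'-y|>\La^2\}}$. By \eqref{iso} and \eqref{crude},
\[
\|U_1(y)-\cK_11(y)\|_2^2\les\eps\La^2+e^{-2\La^2}+\eps^2 .
\]
Proposition \ref{prop:block} gives $\|\cK_11(y)-Z(\ell,y)\|_2\les\rho+e^{-\La^2/5}$. As $e^{-\La^2/5}\le\eps$ for $C_1\ge3$, this proves \eqref{init1}.

\step{Step 2: Removing long steps.} For $r\ge2$ define $V_r=(\cK_r-F_r)V_{r-1}$. Then $\nm{V_r}\le C^r$. By \eqref{init2} and induction,
\[
\nm{U_n-V_n}\le C^ne^{-\La^2/5},
\]
where $C$ does not depend on $C_1$. Let $(s,y)$ be as in the theorem. Then $n\le M/\ell$, $|y|\le M$, $\E Z(s,y)\ge e^{-CM}$ and $|v-\hat v|(s,y)\le e^{-\ell/\eps^2}$. By the Cauchy--Schwarz inequality and \eqref{neg},
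\begin{equation}\label{far}
\E\frac{|v(s,y)-V_n(y)|}{Z(s,y)}\le e^{CM-C_1^2M/5}\le e^{-M}\le\eps,
\end{equation}
once $C_1$ is large enough.

\step{Step 3: Applying the stability estimate.} Put $D_1=V_1-Z(\ell,\cdot)$, $A_1=0$ and $V_0=1$. Then $V_r=(\cZ_{r,r}+D_r+A_r)V_{r-1}$ for all $r\ge1$.

The operator $A_r$ need not have a kernel. We therefore substitute the recursion repeatedly into the term $A_rV_{r-1}$. This gives \eqref{rec} with the kernels
\[
D_{r,r}=D_r,\qquad D_{j,r}(y,\cdot)=A_r\cdots A_{j+1}\big[(\cZ_{j,j}+D_j)(y,\cdot)\big]\quad(j<r).
\]
For $l,l'\ge\ell$ we have $p_l^2*p_{l'}^2\les p_{l+l'}^2$ and $p_l^2*1\les1$. Thus Proposition \ref{prop:block} (i)--(ii), (Z2) and \eqref{init1} allow us to take
\[
d_{1,1}\les\rho+\eps^{1/2}\La,\qquad d_{r,r}\les\rho\quad(r\ge2),\qquad d_{j,r}\le C(C\eps)^{r-j}\quad(j<r).
\]
The same bounds justify exchanging the operators $A_r$ with the integral in $y$. For small $\eps$, Proposition \ref{prop:stab} gives
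\[
\E\log\Big(1+\Big|\frac{V_n(y)}{Z(s,y)}-1\Big|\Big)\les M\rho+\eps^{1/2}\La\les\Delta .
\]
We conclude with \eqref{far} and the inequality $\log(1+p+q)\le\log(1+p)+q$ for $p,q\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} {\rm(ii)--(iii)}]
For fixed $\nu$, both $\eps$ and $\vt$ are constant multiples of $1/m$. For (ii), take $\ell$ small and $M=\log(1/\eps)$. Then $\Delta\to0$, so $v/Z\to1$ in probability at each of finitely many given points.

For (iii), take $\ell=1$ and $M=\max(T,\log(1/\eps))$. The assumption on $t$ means that $1\ll T\ll\eps^{-1/4}$, so again $\Delta\to0$. The point $(t,0)$ corresponds to $(s,y)=(T,0)$. By \eqref{chaos} and \eqref{llt}, $\E v(T,0)\sim\E Z(T,0)$. Hence
\[
\frac{u(t,0)}{\E u(t,0)}=(1+o_\PP(1))\frac{Z(T,0)}{\E Z(T,0)},
\]
and (Z3) applies.
\end{proof}

\subsection{Increasing subsequences}

\begin{proof}[Proof of Theorem \ref{thm:perm}]
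We first treat a Poisson number of points, and then return to permutations of fixed size.

\step{Step 1: The generating function solves the wave equation.} Put $w=k^2/n$, and let $\Pi$ be a Poisson process of intensity $1/w$ on the square $[0,k]^2$. It has $n$ points on average, and $n$ need not be an integer here. Let $Y_j$ be the number of $j$-point subsets of $\Pi$ that are increasing in both coordinates, with $Y_0=1$. Then $\E Y_j=n^j/j!^2$.

Keep each point of $\Pi$ independently with probability $\alpha\in(0,1]$, and call the result $\Pi'$. Define
\[
\mathcal F(\theta)=\sum_{j\ge0}(we^{i\theta})^j\,\E[Y_j\mid\Pi'],\qquad|\theta|\le\pi .
\]
By the Mecke formula, $w^j\E[Y_j\mid\Pi']$ is the mass of the set of increasing $j$-tuples under the $j$-th power of the measure $w\Pi'+(1-\alpha)\,da\,db$.

Take $m=4$ and $\nu=(2\alpha/w)\delta_{2w}$, so that $a=t+x$ and $b=t-x$. The measure above is then $\frac12(m\,dt\,dx+L)$. So $\frac12\mathcal F(\theta)$ is the Picard series of the delta solution at $(t,x)=(k,0)$, with $\eta=e^{i\theta/2}$. From \eqref{scales} and \eqref{coord},
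\begin{equation}\label{dict}
\eps=\frac{\alpha w}2,\qquad\vt=2w\eps,\qquad s=2\eps^2k=\alpha^2T_n,\qquad
\mathcal F(\theta)=\eps\eta^{-2}e^{2\eta k}v_\eta(s,0),
\end{equation}
where $v_\eta$ shows the dependence of $v$ on $\eta$.

\step{Step 2: Extracting the length $k$.} Put $M=\max(s,\log(1/\eps))$. Suppose that $\eps\to0$, $s\ge2\ell$ and $\Delta\to0$. We claim that
\begin{equation}\label{claim}
\frac{\E[Y_k\mid\Pi']}{\E Y_k}=(1+o_\PP(1))\,\zeta_s .
\end{equation}
Write $Z=Z(s,0)$ and
\[
\Phi(\theta)=\frac{e^{-ik\theta}\mathcal F(\theta)}{\eps e^{2k}Z}=\varphi(\theta)\frac{v_\eta(s,0)}Z,\qquad
\varphi(\theta)=\eta^{-2}e^{2k(\eta-1)-ik\theta}.
\]
We have $k\to\infty$ and $|\varphi(\theta)|\le e^{-ck\theta^2}$. Laplace's method gives $\int_{-\pi}^\pi\varphi\,d\theta\sim\sqrt{4\pi/k}$.

Consider first large $\theta$. If $\re\eta\ge\frac12$, then $\|v_\eta(s,0)\|_2\le e^{CM}$ by \eqref{crude} and Lemma \ref{lem:conv} (i). If $0\le\re\eta<\frac12$, the inequality $|I_0(z)|\le I_0(\re z)$ lets us dominate the kernel $e^{\eta(a+b)}g_0$ by four times the same kernel at $\eta=\frac12$. In both cases, with \eqref{neg},
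\[
\E|\Phi(\theta)|\le\exp\big(CM-2k+2k\max(\re\eta,\tfrac12)\big)\le e^{CM-ck\theta^2}.
\]
Put $\theta_0=C_2\sqrt{M/k}$ with $C_2$ large. The integrals of $|\varphi|$ and $\E|\Phi|$ over $\theta_0\le|\theta|\le\pi$ are then $o(k^{-1/2})$.

For $|\theta|\le\theta_0$, condition \eqref{eta} holds with a fixed $C_0$, because $k\ge\ell/\eps^2$. The coefficients of $\mathcal F$ are nonnegative, so $|\Phi(\theta)|\le\Phi(0)$. By \eqref{main}, the event $\{\Phi(0)\le2\}$ has probability tending to one. On this event, with $q=ck\theta^2$ and $J=|v_\eta(s,0)/Z-1|$,
\[
|\Phi(\theta)-\varphi(\theta)|\le\min(3,e^{-q}J)\le\frac{3\log(1+J)}{1+q}.
\]
The last inequality follows from concavity in $J$, since it holds at $J=0$ and at $J=3e^q$. By \eqref{main} in the form proved in Subsection \ref{SS:KPZ}, the integral of the right side over $|\theta|\le\theta_0$ has expectation $O(\Delta k^{-1/2})$.

Therefore $\int_{-\pi}^\pi\Phi\,d\theta=(1+o_\PP(1))\sqrt{4\pi/k}$. Since $Z=\zeta_s/(2\eps\sqrt{\pi k})$, Fourier inversion gives
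\[
w^k\E[Y_k\mid\Pi']=\frac{\eps e^{2k}Z}{2\pi}\int_{-\pi}^\pi\Phi\,d\theta=(1+o_\PP(1))\frac{e^{2k}}{2\pi k}\,\zeta_s .
\]
On the other hand, $w^k\E Y_k=k^{2k}/k!^2\sim e^{2k}/(2\pi k)$. This proves \eqref{claim}.

\step{Step 3: Parts (i) and (ii).} Take $\alpha=1$, so that $s=T_n$ and $\vt=4\eps^2$. The condition $k\ll n^{12/29}$ says exactly that $T_n\ll\eps^{-2/5}$, and it gives $\Delta\to0$. By \eqref{claim}, the continuity of $Z$ and (Z3), parts (i) and (ii) hold for $Y_k/\E Y_k$.

Now construct the permutation and two Poisson processes, of mean sizes $n_\pm=n\pm n^{11/20}$, from one sequence of independent uniform points. With probability tending to one, $Y_k^-\le X_{n,k}\le Y_k^+$. Since $kn^{-9/20}\to0$ and $k^2/n\to0$, the three means are asymptotically equal. Also $T_{n_\pm}-T_n\to0$. Both bounds thus have the required limit law, and so does $X_{n,k}$.

\step{Step 4: Part (iii).} If $k>3\sqrt n$, then $\E X_{n,k}\le(e^2n/k^2)^k\to0$, so $X_{n,k}=0$ with probability tending to one. We may therefore assume $k\le3\sqrt n$.

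Fix $s\ge2$ and take $\alpha=\sqrt{s/T_n}$, which is at most $1$ for large $n$. By \eqref{dict}, $\eps=\sqrt{s/(2k)}\to0$ and $\vt\le18\eps$, so $\Delta\to0$. Jensen's inequality and \eqref{claim} give
\[
\limsup_{n\to\infty}\E\min\Big(1,\frac{Y_k}{\E Y_k}\Big)\le\E\min(1,\zeta_s).
\]
By (Z3), the right side tends to zero as $s\to\infty$. Hence $Y_k/\E Y_k\to0$ in probability.

Apply this with mean size $n+B\sqrt n$, for a fixed $B\ge1$. In the construction of Step 3, $X_{n,k}\le Y_k$ with probability at least $1-C/B^2$. The ratio $\E Y_k/\E X_{n,k}$ stays bounded, because $k\le3\sqrt n$. Letting $n\to\infty$ and then $B\to\infty$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJRS} T. Alberts, C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen, \emph{The Green's function of the parabolic Anderson model and the continuum directed polymer}, arXiv:2208.11255.

\bibitem{AKQ} T. Alberts, K. Khanin and J. Quastel, \emph{The intermediate disorder regime for directed polymers in dimension $1+1$}, Ann. Probab. 42 (2014).

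\bibitem{ACQ} G. Amir, I. Corwin and J. Quastel, \emph{Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions}, Comm. Pure Appl. Math. 64 (2011).

\bibitem{BDJ} J. Baik, P. Deift and K. Johansson, \emph{On the distribution of the length of the longest increasing subsequence of random permutations}, J. Amer. Math. Soc. 12 (1999).

\bibitem{BLW} R.M. Balan, M. Le Gall and J. Wang, \emph{Gaussian fluctuations for the parabolic Anderson model with L\'evy white noise}, arXiv:2607.02742.

\bibitem{BN} R.M. Balan and C.B. Ndongo, \emph{Intermittency for the wave equation with L\'evy white noise}, Statist. Probab. Lett. 109 (2016).

\bibitem{BS} R.M. Balan and W.D. Stephenson, \emph{Gaussian fluctuations for hyperbolic Anderson model with L\'evy colored noise}, arXiv:2602.23137.

\bibitem{BXZ} R.M. Balan, P. Xia and G. Zheng, \emph{Almost sure central limit theorem for the hyperbolic Anderson model with L\'evy white noise}, arXiv:2310.10784.

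\bibitem{BZ} R.M. Balan and G. Zheng, \emph{Hyperbolic Anderson model with L\'evy white noise: spatial ergodicity and fluctuation}, Trans. Amer. Math. Soc. 377 (2024); arXiv:2302.14178.

\bibitem{BZ2} R.M. Balan and G. Zheng, \emph{Central limit theorem for stochastic nonlinear wave equation with pure-jump L\'evy white noise}, arXiv:2504.18672.

\bibitem{CSZ} F. Caravenna, R. Sun and N. Zygouras, \emph{Polynomial chaos and scaling limits of disordered systems}, J. Eur. Math. Soc. 19 (2017).

\bibitem{CF} S. Cerrai and M. Freidlin, \emph{Smoluchowski--Kramers approximation for a general class of SPDEs}, J. Evol. Equ. 6 (2006).

\bibitem{Co} C. Cosco, \emph{The intermediate disorder regime for Brownian directed polymers in Poisson environment}, Indag. Math. 30 (2019).

\bibitem{DM} R.C. Dalang and C. Mueller, \emph{Intermittency properties in a hyperbolic Anderson problem}, Ann. Inst. Henri Poincar\'e Probab. Stat. 45 (2009).

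\bibitem{Fo} N. Fournier, \emph{Simulation and approximation of L\'evy-driven stochastic differential equations}, ESAIM Probab. Stat. 15 (2011).

\bibitem{KQ} A. Krishnan and J. Quastel, \emph{Tracy--Widom fluctuations for perturbations of the log-gamma polymer in intermediate disorder}, Ann. Appl. Probab. 28 (2018).

\bibitem{LW} M. Le Gall and J. Wang, \emph{Central limit theorem for stochastic nonlinear heat equation with pure-jump L\'evy white noise}, arXiv:2609.29023.

\bibitem{MF} G.R. Moreno Flores, \emph{On the (strict) positivity of solutions of the stochastic heat equation}, Ann. Probab. 42 (2014).

\bibitem{P06} R.G. Pinsky, \emph{Law of large numbers for increasing subsequences of random permutations}, Random Structures Algorithms 29 (2006).

\bibitem{P07} R.G. Pinsky, \emph{When the law of large numbers fails for increasing subsequences of random permutations}, Ann. Probab. 35 (2007).

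\bibitem{QS} J. Quastel and S. Sarkar, \emph{Convergence of exclusion processes and the KPZ equation to the KPZ fixed point}, J. Amer. Math. Soc. 36 (2023).

\bibitem{Ra} J. Ransford, \emph{Universality of directed polymers in the intermediate disorder regime}, preprint (2024).

\bibitem{Rio} E. Rio, \emph{Upper bounds for minimal distances in the central limit theorem}, Ann. Inst. Henri Poincar\'e Probab. Stat. 45 (2009).

\bibitem{Vi} B. Vir\'ag, \emph{The heat and the landscape I}, arXiv:2008.07241.

\bibitem{Wu} X. Wu, \emph{The KPZ equation and the directed landscape}, arXiv:2301.00547.

\end{thebibliography}

\end{document}
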